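\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Completeness of the Bethe ansatz with generic boundaries]{Completeness of the Bethe ansatz for open spin chains\\ and the spectrum of the $q$-Onsager hierarchy}
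\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the spectral problem for the open XXZ spin chain with generic non-diagonal boundary fields, and for its $U_q(\widehat{gl}_{2m})$ analogues. Our Bethe equations prescribe the Wronskian of $m$ finite linear combinations of Askey--Wilson functions. Their solutions form a fibre of a finite map $\PP^{N_1}\times\cdots\times\PP^{N_m}\to\PP^N$. For $q$ not a root of unity, and under explicit non-resonance conditions on the boundary parameters, we prove that the algebra of conserved charges is the coordinate ring of this fibre, and that the space of states is its regular representation. Eigenvectors and solutions are therefore in bijection. The homogeneous chain is included. For the XXZ chain with $N$ sites the equations are $N$ explicit quadrics in $\PP^N$, and the commuting hierarchy of the $q$-Onsager algebra acts with one-dimensional joint eigenspaces.
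\end{abstract}

\maketitle

{\small MSC: 82B23; 81R50; 20C08; 33D45.}

{\small {\bf Keywords}: Bethe ansatz; Reflection equation; $q$-Onsager algebra; Baxter operators; Askey--Wilson functions}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A Bethe ansatz is called complete when the solutions of its equations correspond bijectively to the joint eigenvectors of the conserved charges. For periodic XXX chains, Mukhin, Tarasov and Varchenko proved this in a strong form: the charges generate the coordinate ring of a fibre of a Wronski map, and they act by its regular representation \cite{MTV09,MTV14}; see also \cite{CLV}.

Open chains are built from solutions of the reflection equation \cite{Sk}. The basic example is the XXZ chain with an arbitrary magnetic field at each end. Its conserved charges come from a commutative subalgebra of the $q$-Onsager algebra $O_q$ \cite{BK05}, and finding their spectrum has been a main motivation for the study of $O_q$. Baseilhac and Gainutdinov \cite{BG} have recently expressed the generating function of these charges in the root vectors of $O_q$, by means of an FRT presentation. Universal boundary transfer matrices in higher rank are constructed in \cite{AV}. These works produce the commuting operators. The present paper determines their spectrum on the spin chain.

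Generic boundary fields leave no reference state for the algebraic Bethe ansatz. For the XXZ chain, the following approaches are available.
\begin{itemize}
\item[(i)] The usual Bethe ansatz applies when the two boundaries satisfy a constraint \cite{CLSW,Ne04}.
\item[(ii)] The representation theory of $O_q$ gives the energies as roots of characteristic polynomials \cite{BK07}.
\item[(iii)] Bethe equations for generic boundaries are obtained from an inhomogeneous TQ-relation \cite{CYSW13,ABGP}, or from the associated Q-system \cite{Ne20}. A non-polynomial Q-operator is given in \cite{LP}.
\item[(iv)] Separation of variables proves simplicity of the spectrum, and completeness of the inhomogeneous TQ-relation, for chains with generic inhomogeneities \cite{Ni,KMN}.
\end{itemize}
The nearest-neighbour Hamiltonian belongs to the \emph{homogeneous} chain, where the basis of separated variables degenerates. A limiting argument does not show that the solutions of the Bethe equations survive there, nor does it count the eigenvectors. To our knowledge, completeness for the homogeneous chain with generic boundaries has not been proved. In higher rank, nested equations \cite{CYSW14} and separated variables for inhomogeneous chains \cite{MN} are known for rational R-matrices. We know of no completeness theorem for Bethe equations with generic non-diagonal boundaries in higher rank.

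\subsection{Goal \& Main results}
We consider chains of $N$ sites with local space $\C^{2m}$, in which both boundaries exchange the states $r$ and $-r$ for $1\le r\le m$. The case $m=1$ is the open XXZ chain. The number $N_r$ of sites in the states $\pm r$ is conserved, and $L$ denotes the corresponding sector. We write $t=q^2$. The boundary parameters are subject only to the explicit conditions of Definition~\ref{def:gen}. We obtain the following.
\begin{enumerate}
\item[(a)] Let $E_r$ be the span of $N_r+1$ consecutive Askey--Wilson functions defined in \eqref{eq:Er}. For inhomogeneities $z_1,\dots,z_N$, the Bethe equations are
\[
\Wr(Q_1,\dots,Q_m)\ \propto\ \prod_{j=1}^N(\zeta+\zeta^{-1}-z_j-z_j^{-1}),\qquad Q_r\in\PP(E_r).
\]
By Theorem~\ref{thm:main}, the algebra of conserved charges is the coordinate ring of the scheme of solutions, and $L$ is a free module of rank one over it. Each solution gives exactly one eigenline, and all eigenlines arise. The energy is given by \eqref{eq:energy}. The theorem applies at $z_1=\cdots=z_N=1$.
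\item[(b)] When the $z_j$ are variables, the algebra of charges is the ring of functions on $(\C^*)^m\times\C^{N-m}$ (Theorem~\ref{thm:univ}). In particular, the eigenvalues in a sector form a single irreducible variety. In the Hermitian regime of Corollary~\ref{cor:herm}, the Bethe equations have exactly $\dim L$ distinct solutions.
\item[(c)] For the homogeneous XXZ chain, the hierarchy of $O_q$ generates the whole algebra of charges. This algebra has dimension $2^N$ and one-dimensional joint eigenspaces (Theorem~\ref{thm:xxz}).
\end{enumerate}

The proof uses neither a reference state nor separated variables. We let the double affine Hecke algebra of type $C^\vee C_N$, at the critical level, act on $L$-valued Laurent polynomials in the $z_j$. One of its Cherednik operators becomes a $2N\times2N$ Lax matrix over the algebra of charges. A kernel identity turns the left eigenvectors of this matrix into Askey--Wilson Q-functions. Their degrees are forced to drop, and taking cofactors then yields a solution of the Bethe equations. A comparison of ranks finishes the argument.

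The form of the main theorem is modelled on \cite{MTV09,MTV14}. The link between Wronskians, Lax matrices and Cherednik algebras is due, in the rational case, to Wilson \cite{Wi} and to Mukhin, Tarasov and Varchenko \cite{MTVc}. The use of Cherednik operators as Lax matrices follows Chalykh \cite{Cha}, and our kernel is a non-symmetric variant of Mimachi's dual Cauchy kernel \cite{Mi}.

\subsection{Perspectives}
The following questions are not settled here.
\begin{itemize}
\item {\bf Other chains.} We do not treat an odd number of states, higher spins, roots of unity, or resonant boundaries. The last case includes the stochastic point of the exclusion process.
\item {\bf Fusion.} For $m>1$, our algebra contains every transfer matrix, because it is maximal commutative. We do not prove that the fused transfer matrices generate it.
\end{itemize}

\subsection{Text organization}
Section~\ref{sec:chains} introduces the chains and their Bethe algebras. In Section~\ref{sec:wr} we construct the Wronski map and state the main theorem. The Q-functions are obtained in Section~\ref{sec:lax}, and the theorem is proved in Section~\ref{sec:proof}. Section~\ref{sec:xxz} treats the XXZ chain. Appendix~\ref{app} describes $L$ as a module over the affine Hecke algebra.

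\smallskip
{\bf Notations.} Throughout, $t\in\C^*$ is not a root of unity, $x(\zeta)=\zeta+\zeta^{-1}$ and $\one=(1,\dots,1)$. The degree and the leading coefficient of a function of $\zeta$ refer to its expansion at $\zeta=\infty$. We put
\[
P(\zeta)=\prod_{j=1}^N\bigl(x(\zeta)-x(z_j)\bigr).
\]

\section{Open chains and their Bethe algebras}\label{sec:chains}
We first recall the Hecke algebra description of the chains. We then define the algebra of conserved charges and show that it has a cyclic vector.

\subsection{The chains}
Let $\C^{2m}$ have basis $|r\rangle$, $r=\pm1,\dots,\pm m$, and fix $a,b,c,d,\xi_1,\dots,\xi_m\in\C^*$. For $0<i<N$, let $T_i$ act on the sites $i,i+1$ of $(\C^{2m})^{\otimes N}$ by
\[
|r,r'\rangle\mapsto|r',r\rangle\quad(r\ge r'),\qquad
|r,r'\rangle\mapsto(1-t)|r,r'\rangle+t|r',r\rangle\quad(r<r').
\]
Let $T_0$ act on the first site and $T_N$ on the last one: for $r>0$,
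\begin{align*}
T_0|{-r}\rangle&=\xi_r|r\rangle,& T_0|r\rangle&=(1+cd)|r\rangle-cd\,\xi_r^{-1}|{-r}\rangle,\\
T_N|r\rangle&=|{-r}\rangle,& T_N|{-r}\rangle&=(1+ab)|{-r}\rangle-ab\,|r\rangle .
\end{align*}
These operators represent the affine Hecke algebra $H$ of type $C_N$, with $(T_i-1)(T_i+t_i)=0$, where $t_0=-cd$, $t_N=-ab$ and $t_i=t$ otherwise; see \cite{SV,CGGW}. Indeed, $T_1,\dots,T_N$ act by the usual permutation modules of the finite Hecke algebra, and $T_{N-1},\dots,T_0$ are their mirror images up to a diagonal change of basis. The Hamiltonian is
\[
\cH=\frac{T_0-1}{(1-c)(1-d)}+\sum_{i=1}^{N-1}\frac{T_i-1}{1-t}+\frac{T_N-1}{(1-a)(1-b)} .
\]
For $m=1$ it is the XXZ Hamiltonian with general boundary fields, up to a diagonal change of basis, a factor and an additive constant.

Let $L$ be the span of the words with $N_r$ letters $\pm r$ for each $r$. A species with $N_r=0$ can be deleted, so we assume that all $N_r\ge1$. We have $\dim L=2^NN!/(N_1!\cdots N_m!)$.

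\begin{defn}\label{def:gen}
The boundary parameters are called generic if
\begin{itemize}
\item[(G1)] none of $a^2,b^2,c^2,d^2,ab$ lies in $t^\Z$;
\item[(G2)] no $\xi_r$ lies in $t^\Z\cdot\{1,ab,ac,ad,bc,bd,cd,abcd\}$;
\item[(G3)] the $2m$ numbers $\xi_r$ and $abcd/\xi_r$ are distinct modulo $t^\Z$.
\end{itemize}
\end{defn}
We assume this from now on. Put
\[
\kappa=t^{2N-2}abcd,\qquad \theta_r=t^{-(N_1+\cdots+N_r)}\xi_r,\qquad \theta^*=\frac{abcd}{t\,\theta}\quad(\theta\in\C^*).
\]
Let $T'=T_1\cdots T_{N-1}T_NT_{N-1}\cdots T_1$ and $Y=T'T_0$. Both commute with $T_2,\dots,T_N$. By (G1), the Poincar\'e polynomial of the finite Hecke algebra $\langle T_1,\dots,T_N\rangle$ does not vanish. This algebra therefore contains an idempotent $e$ projecting onto the vectors fixed by $T_1,\dots,T_N$. The next lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:L}
The $H$-module $L$ is irreducible and contains a vector $\omega\ne0$ fixed by $T_1,\dots,T_N$. The operator $Y$ is diagonalizable on $L$, with eigenvalues $t^N\theta_r$ and $t^{N-N_r}\theta_r^*$, $1\le r\le m$. The component of $\omega$ in each eigenspace is nonzero.
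\end{lem}

\subsection{Scattering operators}
Let $\K=\C(z_1,\dots,z_N)$. Let $s_0$ invert $z_1$, let $s_N$ invert $z_N$, and let $s_i$ exchange $z_i$ and $z_{i+1}$ for $0<i<N$. Set
\[
\gamma_0=\frac{(1-cz_1)(1-dz_1)}{1-z_1^2},\qquad
\gamma_i=\frac{z_i-tz_{i+1}}{z_i-z_{i+1}},\qquad
\gamma_N=\frac{(z_N-a)(z_N-b)}{z_N^2-1},
\]
and $R_i=1+\gamma_i^{-1}(T_i-1)$. Thus $R_0=K^{\rm l}(z_1)$ and $R_N=K^{\rm r}(z_N)$ are the K-matrices, and $R_i=\check R_{i,i+1}(z_i/z_{i+1})$ is the R-matrix in braid form. By the Yang--Baxter, reflection and unitarity equations, the operators $\hat s_i=R_is_i$ define an action of the affine Weyl group on $L\otimes\K$ \cite{Che,SV}. Let $W=\langle\hat s_1,\dots,\hat s_N\rangle$ be the finite Weyl group. The translations
\[
S_1=\hat s_1\cdots\hat s_N\cdots\hat s_1\hat s_0,\qquad S_{j+1}=\hat s_jS_j\hat s_j
\]
are commuting $\K$-linear operators, called scattering operators. Explicitly,
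\begin{equation}\label{eq:S1}
S_1=\check R_{12}(z_1/z_2)\cdots\check R_{N-1,N}(z_1/z_N)\,K^{\rm r}(z_1)\,\check R_{N-1,N}(z_1z_N)\cdots\check R_{12}(z_1z_2)\,K^{\rm l}(z_1^{-1}).
\end{equation}
They are special values of Sklyanin's transfer matrix \cite{Vl}.

A point $z\in(\C^*)^N$ is \emph{admissible} if $z_i^{\pm1}z_j^{\pm1}\ne t$ and $z_j^{\pm1}\notin\{a,b,c,d\}$ for all $i,j$ and all signs. The $R_i$ and $S_j$ are regular and invertible at such points. The point $\one$ is admissible.

\begin{defn}
Let $\cC=\K[S_1^{\pm1},\dots,S_N^{\pm1}]\subset\operatorname{End}(L)\otimes\K$. For admissible $z$, the Bethe algebra $\cB(z)\subset\operatorname{End}(L)$ consists of the values at $z$ of those elements of $\cC$ which are regular at $z$.
\end{defn}

The algebra $\cB(z)$ contains the $S_j(z)$. By \eqref{eq:S1} and unitarity, $S_1=1$ on the hyperplane $z_1=1$. Differentiating \eqref{eq:S1} gives
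\begin{equation}\label{eq:H}
\cH=\frac{S_1-1}{2(z_1-1)}\Big|_{z=\one}\ \in\ \cB(\one).
\end{equation}
By Proposition~\ref{prop:cyc}(1) below, $\cC$ contains every rational operator that commutes with the $S_j$. So $\cB(z)$ contains the transfer matrices as well.

\subsection{The universal Bethe algebra}
Let $\cV=L[z_1^{\pm1},\dots,z_N^{\pm1}]$ and $\Lambda=\C[z_1^{\pm1},\dots,z_N^{\pm1}]^W$. The ring $\Lambda$ is freely generated by the non-leading coefficients of $P$ as a polynomial in $x(\zeta)$. The operators
\[
\hat T_i=1+\gamma_i(\hat s_i-1)=T_is_i+(1-\gamma_i)(1-s_i)
\]
satisfy the relations of $H$, by the same computation as in Noumi's representation \cite{Sa}. They preserve $\cV$ and restrict to $T_i$ on $L$. The group $W$ acts on $\cC$ by conjugation. We set
\[
\F=\cC^W,\qquad \cB=\{A\in\F\mid A\omega\in\cV\}.
\]
By Galois descent, $\cC=\F\otimes_{\K^W}\K$. The elements of $\F$ commute with $W$ and with the translations, hence with all $\hat s_i$ and $\hat T_i$.

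\begin{prop}\label{prop:cyc}
\begin{enumerate}
\item The map $\cC\to L\otimes\K$, $A\mapsto A\omega$, is bijective. In particular $\cC$ is its own commutant, and $\dim_{\K^W}\F=\dim L$.
\item $\cB$ is a ring and a finitely generated projective $\Lambda$-module of rank $\dim L$.
\item For admissible $z$ we have $\cB\otimes_\Lambda\C_z\cong\cB(z)$, and $L$ is a free $\cB(z)$-module with generator $\omega$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathbb H$ be the algebra generated by the $z_j^{\pm1}$ and the $\hat T_i$, and let $\hat e\in\mathbb H$ be the image of $e$. As $L$ is irreducible, $\cV=\mathbb H\omega$. Hence $\cV^W=\hat e\cV=\hat e\,\mathbb H\omega$. Each element of the affine Weyl group is a translation times an element of $W$. So each element of $\hat e\,\mathbb H$ acts on $\cV^W$ like some element of $\cC$. Since $\cV^W$ spans $L\otimes\K$, the vector $\omega$ is cyclic for the commutative algebra $\cC$. This proves (1).

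The bijection in (1) is $W$-equivariant, so it identifies $\cB$ with $\cV^W$. We have just seen that the elements of $\cC$ which send $\omega$ into $\cV^W$ preserve $\cV^W$. Thus $\cB$ is a ring. Finally, $\cV^W=\hat e\cV$ is a direct summand of the free $\Lambda$-module $\cV$. This proves (2).

On the admissible set, $\cV$ is a $W$-equivariant vector bundle. The stabilizer of a point is generated by conjugates of $s_1,\dots,s_N$. It acts trivially on the fibre, because $R_i=1$ on the fixed locus of $s_i$. Take a function equal to $1$ at $z$ and to $0$ on the rest of the orbit, and multiply it by a vector of $L$. Summing over $W$ and clearing an invariant denominator shows that evaluation $\cV^W\to L$ at $z$ is onto. By equality of ranks, $\cO_z\otimes_\Lambda\cV^W=\cO_z\otimes L$, where $\cO_z$ is the local ring at $z$. So the elements of $\cC$ regular at $z$ form $\cO_z\otimes_\Lambda\cB$, and (3) follows.
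\end{proof}

\section{The Askey--Wilson Wronski map}\label{sec:wr}
We realize Askey--Wilson functions as two-component Laurent polynomials, so that their Wronskians are polynomials as well. The results of Sections~\ref{ss:aw}--\ref{ss:E} remain valid when the constants are extended to any field containing $\C$.

\subsection{Askey--Wilson modules}\label{ss:aw}
Let $\sigma_0\colon\zeta\mapsto1/\zeta$ and $\sigma_1\colon\zeta\mapsto1/(t\zeta)$. Put
\[
\beta_0=\frac{(1-c\zeta)(1-d\zeta)}{1-\zeta^2},\qquad
\beta_1=\frac{(\zeta-a/t)(\zeta-b/t)}{\zeta^2-1/t},\qquad \bar\beta_i=\sigma_i\beta_i .
\]
Then $\bar\beta_1=(1-a\zeta)(1-b\zeta)/(1-t\zeta^2)$, $\beta_0+\bar\beta_0=1-cd$ and $\beta_1+\bar\beta_1=1-ab/t$. Let $\theta$ belong to one of the sets $t^\Z\theta_r$, $t^\Z\theta_r^*$, and define
\[
U_0=\begin{pmatrix}0&1\\-cd&1+cd\end{pmatrix},\qquad
U_1=\begin{pmatrix}1+ab/t&-\theta/(cd)\\ \theta^*&0\end{pmatrix}.
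\]
These matrices have eigenvalues $1,cd$ and $1,ab/t$ respectively. The product $U_1U_0$ is upper triangular with diagonal $(\theta,\theta^*)$. On $\C(\zeta)^2$ we define
\[
\hat\sigma_i=k_i(\zeta)\sigma_i,\qquad k_i=1+\beta_i^{-1}(U_i-1),\qquad \hat U_i=1+\beta_i(\hat\sigma_i-1),\qquad\nabla=\hat\sigma_1\hat\sigma_0 .
\]
The $\hat\sigma_i$ are involutions, and $\det k_i=\epsilon_i:=-\bar\beta_i/\beta_i$. The $\hat U_i$ satisfy the same quadratic relations as the $U_i$, and they preserve $\cM_\theta=\C[\zeta^{\pm1}]^2$. We call $f\in\cM_\theta$ \emph{symmetric} if $\hat\sigma_1f=f$. In this case $\hat\sigma_0f=\nabla^{-1}f$.

We have $(\nabla f)(\zeta)=(U_1U_0+O(\zeta^{-1}))f(t\zeta)$. By (G3), one can solve recursively for $\Psi_\theta,\Psi_{\theta^*}\in\C[[\zeta^{-1}]]^2$ such that $\nabla\Psi_\alpha=\alpha\Psi_\alpha$ and the constant terms form an eigenbasis of $U_1U_0$. In the expansion $f=f_\theta\Psi_\theta+f_{\theta^*}\Psi_{\theta^*}$, we call the series $f_\alpha\in\C((\zeta^{-1}))$ the \emph{components} of $f$.

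\begin{lem}\label{lem:irr}
No $\C(\zeta)$-line in $\C(\zeta)^2$ is stable under both $\hat\sigma_0$ and $\hat\sigma_1$. Both components of a nonzero symmetric element are nonzero.
\end{lem}
\begin{proof}
Suppose that a stable line is spanned by $f\in\cM_\theta$, chosen without zeros in $\C^*$, and write $\hat\sigma_if=\rho_if$. Then $\rho_i\cdot\sigma_i\rho_i=1$. As $\hat U_if\in\cM_\theta$, the function $\beta_i(\rho_i-1)$ is a Laurent polynomial. So the poles of $\rho_i$ in $\C^*$ are among the zeros of $\beta_i$. By (G1), we also have $\rho_i=1$ at the two fixed points of $\sigma_i$. It follows that
\[
\rho_0=\zeta^{j_0}\prod_{u\in I_0}\frac{\zeta-u}{1-u\zeta},\qquad
\rho_1=t^{(j_1-|I_1|)/2}\zeta^{j_1}\prod_{u\in I_1}\frac{1-u\zeta}{\zeta-u/t},
\]
where $I_0$ and $I_1$ are sublists of $(c,d)$ and $(a,b)$, and $j_i\equiv|I_i|\pmod2$. Compare the leading terms in $\nabla f=\rho_1(\sigma_1\rho_0)f$. We get $j_0=j_1$, and one of $\theta,\theta^*$ lies in $t^\Z\prod_{u\in I_0\cup I_1}u$. Since $|I_0|+|I_1|$ is even, this contradicts (G2).

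If a nonzero symmetric $f$ had a zero component, then $\hat\sigma_0f=\nabla^{-1}f$ would be proportional to $f$. Its line would then be stable.
\end{proof}

\subsection{Wronskians}
Let $n=2m$ and $\cM=\cM_{\theta_1}\oplus\cdots\oplus\cM_{\theta_m}$. The summands are called blocks. An element has $n$ components $f_\alpha$, where $\alpha$ runs over the $\theta_r$ and $\theta_r^*$. Let $\langle\,,\rangle$ be the sum of the determinant forms of the blocks. For symmetric $f\in\cM$, put
\[
f^{(1)}=f,\qquad f^{(2)}=\hat U_0f^{(1)},\qquad f^{(3)}=\hat U_1f^{(2)},\qquad f^{(4)}=\hat U_0f^{(3)},\quad\dots
\]

\begin{defn}
The Wronskian $\Wr(f)\in\C[\zeta^{\pm1}]$ and the cofactor $f^\vee\in\cM$ are defined by
\[
\Wr(f)=\det(f^{(1)},\dots,f^{(n)}),\qquad \langle f^\vee,v\rangle=\det(f^{(1)},\dots,f^{(n-1)},v)\quad(v\in\cM).
\]
\end{defn}
For $m=1$ we have $f^\vee=f$.

\begin{lem}\label{lem:wr}
Let $f\in\cM$ be symmetric.
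\begin{enumerate}
\item $\Wr(f)$ is a polynomial in $x(\zeta)$, and $f^\vee$ is symmetric.
\item There are $\pi,\pi'\in\C(\zeta)$ of degree $0$, independent of $f$, such that
\[
\Wr(f)=\pi\det(\nabla^{-m}f,\dots,\nabla^{m-1}f),\qquad
\langle f^\vee,v\rangle=\pi'\det(\nabla^{1-m}f,\dots,\nabla^{m-1}f,v).
\]
\item Suppose that all blocks of $f$ are nonzero. Up to nonzero complex factors depending only on the degrees, the leading term of $\Wr(f)$ is the product of the leading terms of all the $f_\alpha$. The leading term of $f^\vee_\alpha$ is the same product with $f_{\alpha^*}$ omitted.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $v\wedge\hat U_iv=\beta_i\,v\wedge\hat\sigma_iv$, so $\hat\sigma_i$ multiplies this bivector by $\epsilon_i$. Hence $\hat\sigma_0$ multiplies $f^{(1)}\wedge\cdots\wedge f^{(n)}$ by $\epsilon_0^m$, and $\hat\sigma_1$ multiplies $f^{(1)}\wedge\cdots\wedge f^{(n-1)}$ by $\epsilon_1^{m-1}$. On the other hand, $\hat\sigma_i$ acts on the top exterior power as $\epsilon_i^m\sigma_i$, and $\langle\hat\sigma_iv,\hat\sigma_iv'\rangle=\epsilon_i\,\sigma_i\langle v,v'\rangle$. Both claims follow.

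(2) By induction, $f^{(k)}$ is a combination of the first $k$ terms of the sequence $f,\nabla^{-1}f,\nabla f,\nabla^{-2}f,\dots$. The coefficient of the $k$-th term is a product of transforms of $\beta_0$ and $\beta_1$, so it has degree $0$.

(3) All components are nonzero by Lemma~\ref{lem:irr}. Compute the determinants in (2) in the basis $(\Psi_\alpha)$. Their leading terms are the stated products times Vandermonde determinants in the numbers $t^{\deg f_\alpha}\alpha$. These numbers are distinct by (G3).
\end{proof}

\subsection{Spaces of Q-functions}\label{ss:E}
For $j,j'\in\Z$, define
\[
E(t^j\theta,t^{j'}\theta^*)=\{f\in\cM_\theta\text{ symmetric}\mid \deg f_\theta\le j,\ \deg f_{\theta^*}\le j'\}.
\]
The order of the two arguments is immaterial. They are the eigenvalues of $\nabla$ on the highest allowed terms $\zeta^j\Psi_\theta$ and $\zeta^{j'}\Psi_{\theta^*}$. We also introduce an operator on scalar Laurent polynomials:
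\[
\cD g=\tfrac{ab}{t}\,g+\bar\beta_1\,(g-\sigma_1g).
\]

\begin{lem}\label{lem:E}
\begin{enumerate}
\item The symmetric elements of $\cM_\theta$ are the pairs $(g,h)$ with $g\in\C[\zeta^{\pm1}]$ and $h=(cd/\theta)\cD g$. For $k\ge1$, such a pair lies in $E(t^k\theta,t^k\theta^*)$ if and only if $g\in\operatorname{span}(\zeta^{-k},\dots,\zeta^k)$. It lies in $E(t^k\theta,t^{k-1}\theta^*)$ if and only if $g\in\operatorname{span}(\zeta^{1-k},\dots,\zeta^k)$.
\item $\dim E(t^j\theta,t^{j'}\theta^*)=\max(0,j+j'+1)$.
\item For $\rho\in t^\Z\theta\cup t^\Z\theta^*$, there is a $\C[\zeta^{\pm1}]$-linear isomorphism $\cM_\theta\cong\cM_\rho$ commuting with $\hat\sigma_0$ and $\hat\sigma_1$. It identifies the spaces $E$ with the same arguments.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Symmetry means $U_1f=f+\bar\beta_1(\sigma_1f-f)$. The first coordinate of this equation gives $h$. The second coordinate then follows, because the scalar operator on the right satisfies the quadratic relation of $U_1$. The two spaces are given by $\deg g\le k$ together with $\deg h\le k$, respectively $\deg h\le k-1$. It remains to write $\cD g=(1-\beta_1)g-\bar\beta_1\sigma_1g$, where $\deg(1-\beta_1)<0$ and $\deg\bar\beta_1=0$.

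(2) By Lemma~\ref{lem:wr} for one block, the Wronskian of a nonzero element is a nonzero polynomial in $x(\zeta)$ of degree at most $j+j'$. So the space vanishes when $j+j'<0$. For $j=j'=k\ge1$ it has dimension $2k+1$ by (1). Lowering one index reduces the dimension by at most one. On any path from $(k,k)$ to the line $j+j'=-1$, each step must therefore reduce it by exactly one.

(3) By (2), $E(\rho,\rho^*)$ is spanned by one element $\phi$, and its Wronskian is a nonzero constant. Thus $\phi,\hat U_0\phi$ is a basis of $\cM_\theta$. Consider the operator $\mathbf L=(\hat U_1-ab/t)(\hat U_0-1)$. Since $\hat U_1-ab/t=(1+\hat\sigma_1)\bar\beta_1$, it acts on symmetric elements by
\begin{equation}\label{eq:AW}
\mathbf L=\mathsf A\,(\nabla^{-1}-1)+(\sigma_1\mathsf A)(\nabla-1),\qquad
\mathsf A=\frac{(1-a\zeta)(1-b\zeta)(1-c\zeta)(1-d\zeta)}{(1-\zeta^2)(1-t\zeta^2)} .
\end{equation}
It preserves all the spaces $E$, so $\mathbf L\phi\in\C\phi$. Hence $V=\C\phi+\C\hat U_0\phi$ is stable under $\hat U_0$ and $\hat U_1$. In a basis of $V$, the $\hat\sigma_i$ are given by the original formulas with $U_i$ replaced by $U_i'=\hat U_i|_V$.

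In this basis the leading coefficients of $\Psi_\theta$ and $\Psi_{\theta^*}$ are eigenvectors of $U_1'U_0'$. Its eigenvalues thus have the form $\eta,\eta^*$ with $\eta\in t^\Z\rho$. As $\phi$ is constant in the new basis, it lies in $E(\eta,\eta^*)$, and (2) forces $\eta=\rho$. Take a covector $\lambda\ne0$ with $\lambda U_0'U_1'=\rho^*\lambda$. By Lemma~\ref{lem:irr}, $V$ is irreducible, so $\lambda$ and $\lambda U_0'$ are coordinates on $V$. In these coordinates $U_0',U_1'$ are the matrices defining $\cM_\rho$. The last assertion holds because the isomorphism commutes with $\nabla$.
\end{proof}

Formula \eqref{eq:AW} is the Askey--Wilson operator. Let $\phi_{r,j}$ span the line $E(t^j\theta_r,t^{-j}\theta_r^*)$. These are the eigenfunctions of $\mathbf L$, and we set
\begin{equation}\label{eq:Er}
E_r=E(t^{N_r}\theta_r,\theta_r^*)=\bigoplus_{j=0}^{N_r}\C\phi_{r,j},\qquad
\widetilde E_r=E(t^N\theta_r,t^{N-N_r}\theta_r^*).
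\end{equation}

\subsection{The Bethe equations}
Let $Q=(Q_1,\dots,Q_m)$ with $0\ne Q_r\in E_r$. By Lemma~\ref{lem:wr}, $\Wr(Q)$ is a nonzero polynomial in $x(\zeta)$ of degree at most $N$, and $Q^\vee\in\bigoplus_r\widetilde E_r$. The Wronskian is quadratic in each $Q_r$. We obtain a morphism
\[
\Wr\colon\ \PP(E_1)\times\cdots\times\PP(E_m)\longrightarrow\PP^N,
\]
defined by sections of the ample bundle $\cO(2,\dots,2)$ without common zeros. It is finite and surjective, of degree $2^NN!/(N_1!\cdots N_m!)=\dim L$.

Let $\cX$ be the preimage of the space $\operatorname{Spec}\Lambda$ of polynomials of degree exactly $N$. Write $Q_r=\sum_ju_{r,j}\phi_{r,j}$. By Lemma~\ref{lem:wr}(3), $\cX$ is the open set where all $u_{r,0}u_{r,N_r}\ne0$. Hence
\begin{equation}\label{eq:X}
\cX\cong(\C^*)^m\times\C^{N-m}.
\end{equation}
Let $\cX_z$ be the scheme-theoretic fibre of $\Wr$ over $P$ at the point $z$. It is the scheme of solutions of the \emph{Bethe equations}
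\begin{equation}\label{eq:bethe}
\Wr(Q)\in\C^*\,P(\zeta).
\end{equation}

\begin{thm}\label{thm:main}
Assume that the boundary parameters are generic and that $z$ is admissible.
\begin{enumerate}
\item There is an isomorphism $\cB(z)\cong\cO(\cX_z)$, and $L$ is the regular representation of this algebra.
\item The solutions of \eqref{eq:bethe} are in bijection with the joint eigenlines of $\cB(z)$ in $L$. The multiplicity of a solution is the dimension of the corresponding generalized eigenspace.
\item Let $Q$ be a solution. Then $Q^\vee(z_j)\ne0$, and the corresponding eigenvalue $\mu_j$ of $S_j(z)$ satisfies $(\hat\sigma_0Q^\vee)(z_j)=\mu_j^{-1}Q^\vee(z_j)$. For $z=\one$, the eigenvalue $\cE$ of $\cH$ satisfies
\begin{equation}\label{eq:energy}
\cE\,Q^\vee(1)=\frac{dQ^\vee}{d\zeta}(1)+\frac{U_0-1}{(1-c)(1-d)}\,Q^\vee(1).
\end{equation}
\end{enumerate}
\end{thm}

\section{Q-functions from the Lax operator}\label{sec:lax}
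In this section we construct elements of the spaces $\widetilde E_r$ from the scattering operators.

Let $W'=\langle\hat s_2,\dots,\hat s_N\rangle$ and $\cC'=\cC^{W'}=\F[z_1]$. This algebra is free of rank $2N$ over $\F$. We identify it with $(L\otimes\K)^{W'}$ through $F\mapsto F\omega$. Then $\hat T_0$, $\hat T'=\hat T_1\cdots\hat T_N\cdots\hat T_1$ and $\hat Y=\hat T'\hat T_0$ act $\F$-linearly on $\cC'$. We call $\hat Y$ the Lax operator.

Write $F\mapsto\bar F$ for conjugation by $\hat s_0$. On $\cC'$ it agrees with conjugation by $\hat s_1\cdots\hat s_N\cdots\hat s_1\in W$, and it inverts $z_1$ and $S_1$. Since $\hat s_0\omega=S_1^{-1}\omega$, the quadratic relation for $\hat T_0$ gives
\begin{equation}\label{eq:T0}
cd\,\hat T_0^{-1}F=(1-\bar\gamma_0)F-\gamma_0S_1^{-1}\bar F .
\end{equation}

\subsection{A kernel identity}
Define
\[
u_\zeta=(\zeta^{-1}-z_1)\prod_{j\ge2}\bigl(x(\zeta)-x(z_j)\bigr),\qquad
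v_\zeta=(z_1^{-1}-\zeta)\prod_{j\ge2}\bigl(x(\zeta)-x(z_j)\bigr).
\]

\begin{lem}\label{lem:kernel}
We have $\hat T'u_\zeta=t^N\,\cD v_\zeta$, where $\cD$ acts in the variable $\zeta$.
\end{lem}
\begin{proof}
On $\K\omega$ and for $1\le i\le N$, the operator $\hat T_i$ acts as $1+\gamma_i(s_i-1)$. It fixes $1$ and commutes with $s_i$-invariant functions. For $i<N$ it sends $z_i$ to $tz_{i+1}$, and $z_{i+1}^{-1}$ to $tz_i^{-1}$. Also $\hat T_Nz_N=a+b-ab/z_N$. Applying $\hat T_1,\dots,\hat T_{N-1}$ in turn, we get
\[
\zeta^Nu_\zeta=\prod_j(1-\zeta z_j)\prod_{j\ge2}(1-\zeta/z_j)\ \longmapsto\ \prod_j(1-\zeta z_j)\prod_{j<N}(1-t\zeta/z_j).
\]
Next, $\hat T_N(1-\zeta z_N)=\bar\beta_1(1-t\zeta/z_N)+\zeta(t\bar\beta_1+ab)(z_N^{-1}-\zeta)$. So $\hat T_N$ produces
\[
\bar\beta_1\prod_j(1-t\zeta/z_j)\prod_{j<N}(1-\zeta z_j)+\zeta(t\bar\beta_1+ab)\prod_j(z_j^{-1}-\zeta)\prod_{j<N}(z_j-t\zeta).
\]
Now apply $\hat T_{N-1},\dots,\hat T_1$. The two products over $j<N$ become $\prod_{j\ge2}(1-t\zeta z_j)$ and $t^{N-1}\prod_{j\ge2}(z_j-\zeta)$. The result is
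\[
-(t\zeta)^N\bar\beta_1\,v_{1/(t\zeta)}+(t\zeta)^N(\bar\beta_1+ab/t)\,v_\zeta=(t\zeta)^N\cD v_\zeta .\qedhere
\]
\end{proof}

\subsection{Left eigenvectors}
Let $\F_0$ be a residue field of $\F$, and put $\cC_0'=\cC'\otimes_\F\F_0$. For an element $f$ of an Askey--Wilson module with coefficients in $\F_0$, consider the following condition over $\cC'_0$:
\begin{equation}\label{eq:star}
(\hat\sigma_0f)(z_1)=S_1^{-1}f(z_1).
\end{equation}

\begin{prop}\label{prop:lax}
Let $y\in t^\Z\theta_r\cup t^\Z\theta_r^*$. There is a linear bijection between
\begin{itemize}
\item the $\F_0$-linear forms $\psi$ on $\cC_0'$ such that $\psi\circ\hat Y=y\,\psi$, and
\item the elements $f\in E(y,\kappa/y)\otimes\F_0$ that satisfy \eqref{eq:star}.
\end{itemize}
The coefficients of $f$ are values of $\psi$ on Laurent polynomials in the $z_j$. The image of $f$ in the line $E(y,\kappa/y)/E(y/t,\kappa/y)$ is $\psi(1)$ times a fixed nonzero vector.
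\end{prop}
\begin{proof}
By Lemma~\ref{lem:E}(3), we may work in $\cM_\theta$ with $\theta=t^{-N}y$. Then $E(y,\kappa/y)=E(t^N\theta,t^{N-1}\theta^*)$.

The trace $\Tr=\sum_{w\in W/W'}w\colon\cC'_0\to\F_0$ defines a nondegenerate pairing. So any linear form can be written as $\psi(F)=\Tr(\Phi F)$ with $\Phi\in\cC_0'$. At $\zeta=z_1$, all conjugates of $u_\zeta$ and $v_\zeta$ vanish except those for the identity coset. Therefore
\begin{equation}\label{eq:eval}
\psi(u_\zeta)|_{\zeta=z_1}=\psi(v_\zeta)|_{\zeta=z_1}=\delta\,\Phi,\qquad
\delta=(z_1^{-1}-z_1)\prod_{j\ge2}\bigl(x(z_1)-x(z_j)\bigr),
\end{equation}
and either value determines $\psi$. In particular $\psi\mapsto g(\zeta)=\psi(v_\zeta)$ is injective. By dimension, it is a bijection onto $\operatorname{span}_{\F_0}(\zeta^{1-N},\dots,\zeta^N)$. Lemma~\ref{lem:E}(1) now attaches to $\psi$ an element $f=(g,h)$ of $E(y,\kappa/y)\otimes\F_0$. The coefficient of $\zeta^N$ in $g$ is $-\psi(1)$. This gives the last two assertions.

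It remains to translate the equation $\psi\circ\hat T'=y\,\psi\circ\hat T_0^{-1}$. Apply both sides to $u_\zeta$ and then set $\zeta=z_1$. Lemma~\ref{lem:kernel} computes the left side. The right side follows from \eqref{eq:T0}, \eqref{eq:eval}, and the identities $\Tr\bar F=\Tr F$ and $\bar\delta=-\delta$. The equation is thus equivalent to
\begin{equation}\label{eq:scalar}
h(z_1)=\Xi\bigl(g(z_1)\bigr),\qquad\text{where}\quad \Xi(F)=F+\bar\gamma_0(S_1\bar F-F).
\end{equation}
This is the first coordinate of the equation $U_0f(z_1)=\Xi(f(z_1))$. It implies the second coordinate, since $(\Xi-1)(\Xi-cd)=0$. The vector equation reads $k_0(z_1^{-1})f(z_1)=S_1f(z_1^{-1})$, which is the conjugate of \eqref{eq:star}.
\end{proof}

\begin{cor}\label{cor:drop}
For each $r$, there is a nonzero $f_r\in\widetilde E_r\otimes\F_0$ satisfying \eqref{eq:star}. The operator $\hat Y$ has $2N$ distinct complex eigenvalues on $\cC_0'$.
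\end{cor}
\begin{proof}
Put $y_k=t^{N+k}\theta_r$ for $0\le k<N_r$, and $y^*=\kappa/y_{N_r-1}=t^{N-N_r}\theta_r^*$. The natural map $L\to(L\otimes\K)\otimes_\F\F_0$ is $H$-linear and nonzero, so it is injective. By Lemma~\ref{lem:L}, the $y^*$-component of $\omega$ is nonzero. It is fixed by $T_2,\dots,T_N$, and hence it is an eigenvector of $\hat Y$ in $\cC'_0$. There is then a left eigenvector with the same eigenvalue. Proposition~\ref{prop:lax} gives a nonzero $f_r\in E(y_{N_r-1},y^*)\otimes\F_0$ satisfying \eqref{eq:star}.

Suppose that $f_r\in E(y_k,y^*)\otimes\F_0$ with $0<k<N_r$. Since $E(y_k,y^*)\subset E(y_k,\kappa/y_k)$, the element $f_r$ corresponds to a left eigenvector $\psi$ with eigenvalue $y_k$. By Lemma~\ref{lem:L}, $\omega$ is a sum of eigenvectors with other eigenvalues. Thus $\psi(1)=0$, and $f_r\in E(y_{k-1},y^*)\otimes\F_0$. By induction $f_r$ lies in $E(y_0,y^*)\otimes\F_0=\widetilde E_r\otimes\F_0$.

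The space $\widetilde E_r$ is contained in every $E(y_k,\kappa/y_k)$. So all the $y_k$ and $\kappa/y_k$ are eigenvalues of $\hat Y$. As $r$ varies we obtain $2N$ numbers, which are distinct by (G3).
\end{proof}

\section{Completeness of the Bethe ansatz}\label{sec:proof}
We now pass from the elements $f_r$ to a solution of the Bethe equations, and use it to identify $\cB$.

\subsection{From cofactors to solutions}
Let $f=(f_1,\dots,f_m)$ be as in Corollary~\ref{cor:drop}, and put $\Pi(\zeta)=\prod_{k=2-m}^{m-1}P(t^k\zeta)$. This Laurent polynomial is $\sigma_1$-invariant and has degree $(n-2)N$.

\begin{prop}\label{prop:dual}
The element $Q=f^\vee/\Pi$ lies in $\bigoplus_rE_r\otimes\F_0$, and all its blocks are nonzero. Moreover, $\Wr(Q)\in\F_0^*\,P$ and $Q^\vee\in\F_0^*\,f$.
\end{prop}
\begin{proof}
Choose a $\K$-algebra homomorphism $\cC\otimes_\F\F_0\to\overline\K$ and work over $\overline\K$. The points $t^kz_j^{\pm1}$ are distinct and transcendental over $\C$. So the matrices $k_i$ and the functions $\pi,\pi'$ are regular and invertible at these points.

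Apply $W$ to \eqref{eq:star}. We find that $f$ and $\nabla^{-1}f$ are proportional at each $\zeta=z_j^{\pm1}$, with a nonzero factor. Hence $\nabla^kf$ and $\nabla^{k-1}f$ are proportional at the zeros of $P(t^k\zeta)$. By Lemma~\ref{lem:wr}(2), $\Pi$ divides $f^\vee$, and $\prod_{|k|<m}P(t^k\zeta)$ divides $\Wr(f)$. By Lemma~\ref{lem:wr}(3), $\Wr(f)$ is nonzero of degree at most $\sum_r(2N-N_r)=(n-1)N$. Therefore
\begin{equation}\label{eq:Wrf}
\Wr(f)\in\F_0^*\prod_{|k|<m}P(t^k\zeta),
\end{equation}
and the two components of $f_r$ have degrees exactly $N$ and $N-N_r$. By Lemma~\ref{lem:wr}, $Q$ is symmetric, and the components of $Q_r$ have degrees exactly $N_r$ and $0$. This proves the first assertion, and shows that $\Wr(Q)$ has degree $N$.

We claim that $f$ has no zeros in $\overline\K{}^*$. A zero $\zeta_0$ of $f$ would be a zero of \eqref{eq:Wrf}, so it would be one of the points above. Then $\Wr(f)$ would vanish at the $n$ points $t^{-k}\zeta_0$ with $-m\le k<m$. But by \eqref{eq:Wrf}, each class modulo $t^\Z$ contains at most $n-1$ of its zeros.

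By construction, $\langle Q,\nabla^kf\rangle=0$ for $|k|<m$. As $\nabla$ preserves orthogonality,
\begin{equation}\label{eq:orth}
\langle\nabla^iQ,\nabla^kf\rangle=0\qquad\text{for }|i-k|<m.
\end{equation}
The nonzero vector $f(z_j)$ is proportional to $(\nabla^{-1}f)(z_j)$. It is thus orthogonal to $(\nabla^iQ)(z_j)$ for all $-m\le i<m$. Hence $\Wr(Q)$ vanishes at each $z_j$, and it is a multiple of $P$.

Finally, $f$ and $Q^\vee$ are both orthogonal to the $n-1$ independent vectors $\nabla^iQ$ with $|i|<m$. So $Q^\vee=\varphi f$ for a rational function $\varphi$. Since $f$ has no zeros, $\varphi$ is a Laurent polynomial. It is $\sigma_1$-invariant and has degree $0$, so it is a nonzero constant.
\end{proof}

\subsection{Identification of the Bethe algebra}

\begin{thm}\label{thm:univ}
There is an isomorphism of $\Lambda$-algebras $\cO(\cX)\cong\cB$. Under it, the tautological element $\mathbf Q\in\bigoplus_rE_r\otimes\cO(\cX)$, normalized by $u_{r,N_r}=1$, satisfies
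\begin{equation}\label{eq:univ}
(\hat\sigma_0\mathbf Q^\vee)(z_j)=S_j^{-1}\,\mathbf Q^\vee(z_j),\qquad 1\le j\le N.
\end{equation}
\end{thm}
\begin{proof}
\emph{Step 1: the generic fibre.} Proposition~\ref{prop:dual} gives an $\F_0$-point of the generic fibre of $\cX\to\operatorname{Spec}\Lambda$, that is, a homomorphism of $\K^W$-algebras $\C(\cX)\to\F_0$. The field $\C(\cX)$ has degree $\dim L$ over $\K^W$, and $\F$ has the same dimension. Hence $\F=\F_0=\C(\cX)$. Each block of $f$ is a nonzero multiple of the corresponding block of $\mathbf Q^\vee$. So \eqref{eq:star} and its $W$-conjugates give \eqref{eq:univ}. The ring $\cB$ is integral over $\Lambda$, and $\cO(\cX)$ is integrally closed by \eqref{eq:X}. Thus $\cB\subset\cO(\cX)$.

\emph{Step 2: $f$ can be chosen over $\cB$.} Fix $r$, and let $\ell\ne0$ be the component of $\omega$ for the eigenvalue $y=t^N\theta_r$. By Corollary~\ref{cor:drop}, the spectral projector of $\hat Y$ for $y$ has rank one on $\cC'$, and it is a polynomial in $\hat Y$ with complex coefficients. It has the form $F\omega\mapsto\psi(F)\ell$, where $\psi$ is the left eigenvector with $\psi(1)=1$. If $F$ is a $W'$-invariant Laurent polynomial in the $z_j$, it follows that $\psi(F)\ell\in\cV$. As $L$ is irreducible, some element of $H$ sends $\ell$ to $\omega$. Acting through the $\hat T_i$, this element preserves $\cV$ and commutes with $\F$. Hence $\psi(F)\omega\in\cV$, which means that $\psi(F)\in\cB$.

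Rescale $f_r$ so that it corresponds to $\psi$. By Proposition~\ref{prop:lax}, its coefficients lie in $\cB$, and the leading coefficient of its $\theta_r$-component lies in $\C^*$.

\emph{Step 3: the reverse inclusion.} By Lemma~\ref{lem:wr}(3), the leading coefficients of all components of $\mathbf Q^\vee$ are units of $\cO(\cX)$. By Step 2, $f_r$ is then a unit multiple of the $r$-th block of $\mathbf Q^\vee$. So the components of $f$ have unit leading coefficients. By Lemma~\ref{lem:wr}(3) again, the same holds for $Q=f^\vee/\Pi$.

The coefficients of $Q$ lie in $\cB$, because $\Pi$ has coefficients in $\Lambda$ and leading coefficient in $\C^*$. Write $Q_r=\sum_jb_{r,j}\phi_{r,j}$ with $b_{r,j}\in\cB$. The elements $b_{r,0}$ and $b_{r,N_r}$ are units in the integral extension $\cO(\cX)$ of $\cB$, so they are units in $\cB$. Thus $\cB$ contains all $b_{r,j}/b_{r,N_r}$ and $b_{r,N_r}/b_{r,0}$. These generate $\cO(\cX)$.
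\end{proof}

The coefficients of $\mathbf Q_1,\dots,\mathbf Q_m$ thus act on $L$ at every admissible point. They are the Baxter operators of the chain.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Theorem~\ref{thm:univ} and Proposition~\ref{prop:cyc}(3).

The finite scheme $\cX_z$ is cut out by $N$ equations in a smooth variety of dimension $N$. Its local rings are therefore complete intersections, and their socles are one-dimensional. In the regular representation, these local rings are the generalized eigenspaces, and their socles are the joint eigenspaces. This proves (2).

Suppose that $Q^\vee(z_j)=0$. Since $z$ is admissible, $k_1$ is regular at $1/(tz_j)$. By symmetry, $Q^\vee$ vanishes at this point too. So does $\Wr(Q)=\langle Q^\vee,Q^{(n)}\rangle$, and hence $P(tz_j)=0$. This contradicts admissibility. The formula for $\mu_j$ is the specialization of \eqref{eq:univ}. For $j=1$, that identity can be written as
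\[
\bigl(k_0(z_1)-1\bigr)\mathbf Q^\vee(z_1^{-1})+\mathbf Q^\vee(z_1^{-1})-\mathbf Q^\vee(z_1)=(S_1^{-1}-1)\,\mathbf Q^\vee(z_1).
\]
Divide by $-2(z_1-1)$ and let $z\to\one$. By \eqref{eq:H}, we obtain \eqref{eq:energy}.
\end{proof}

\begin{cor}\label{cor:herm}
Assume in addition that $t>0$, that $a,b,c,d$ are real with $ab<0$ and $cd<0$, and that $|\xi_r|^2=abcd\,t^{2(N_1+\cdots+N_{r-1})+N_r-1}$ for all $r$. Then the Bethe equations of the homogeneous chain have exactly $\dim L$ distinct solutions.
\end{cor}
\begin{proof}
Declare the words $w$ to be orthogonal, with squared norms $(-ab)^{\nu(w)}t^{\iota(w)}$. Here $\nu(w)$ is the number of negative letters, and
\[
\iota(w)=\#\{i<j\mid w_i<w_j\}+\#\{i<j\mid w_i+w_j<0\}.
\]
The defining formulas show that $T_1,\dots,T_N$ are self-adjoint. Changing the first letter from $r$ to $-r$ raises $\iota$ by $2(N_1+\cdots+N_{r-1})+N_r-1$. So $T_0$ is self-adjoint as well.

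On the torus $|z_1|=\cdots=|z_N|=1$ the $R_i$ are unitary, and so are the $S_j$. Hence $\cB(z)$ is stable under adjoints at a generic point of this torus. By Proposition~\ref{prop:cyc}(3), $\cB(z)$ varies continuously with $z$, so $\cB(\one)$ is also stable under adjoints. It is therefore semisimple, and $\cX_\one$ is reduced.
\end{proof}

\section{Applications to the open XXZ chain and to $O_q$}\label{sec:xxz}
In this section $m=1$, $L=(\C^2)^{\otimes N}$ and $\xi=\xi_1$. We first write out the Bethe equations, and then show that the transfer matrix generates the Bethe algebra.

\subsection{Explicit Bethe equations}
Let $k=\lceil N/2\rceil$, and use Lemma~\ref{lem:E} with $\theta=t^{-k}\xi$. A Q-function is then a pair $Q=(g,h)$, where
\[
g(\zeta)=\sum_{j=k-N}^kg_j\zeta^j,\qquad
h(\zeta)=\frac{t^kcd}{\xi}\left(\frac{ab}{t}\,g(\zeta)+\frac{(1-a\zeta)(1-b\zeta)}{1-t\zeta^2}\Bigl(g(\zeta)-g\bigl(\tfrac1{t\zeta}\bigr)\Bigr)\right).
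\]
Let a bar denote the substitution $\zeta\mapsto1/\zeta$. For the homogeneous chain, \eqref{eq:bethe} becomes
\begin{equation}\label{eq:quadrics}
h\bar h+cd\,g\bar g+(\beta_0-1)\,h\bar g+(\bar\beta_0-1)\,g\bar h\ \in\ \C\,(\zeta+\zeta^{-1}-2)^N .
\end{equation}
These are $N$ quadrics in the projective space with coordinates $g_j$. They have $2^N$ solutions counted with multiplicity, and no solution has to be discarded.

\begin{example}
For $N=1$ we have $g=g_0+g_1\zeta$ and $h=(cd/\xi)\bigl(ab\,g_0+(a+b-\zeta^{-1})g_1\bigr)$. Put $A=(1-a)(1-b)$ and $C=(1-c)(1-d)$. Then \eqref{eq:energy} says that $(g(1),h(1))$ is an eigenvector of
\[
\begin{pmatrix}ab/A-1/C& 1/C-\xi/(cdA)\\ abcd/(\xi A)-cd/C& cd/C-1/A\end{pmatrix}.
\]
This matrix has the same trace and determinant as $\cH$.
\end{example}

\subsection{The spectrum of the hierarchy}
Add an auxiliary site $0$ on the left of the chain. Define $K^+(\zeta)$ by the linear equation $\operatorname{tr}_0\bigl(K_0^+(\zeta)\check R_{01}(\zeta^2)\bigr)=K^{\rm l}(\zeta^{-1})$. Solving for its four entries shows that $K^+$ is regular at $\zeta=1$, with $\operatorname{tr}K^+(1)=1$. Sklyanin's transfer matrix is
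\[
\mathsf t(\zeta)=\operatorname{tr}_0\Bigl(K_0^+(\zeta)\,\check R_{01}(\zeta/z_1)\cdots\check R_{N-1,N}(\zeta/z_N)\,K^{\rm r}(\zeta)\,\check R_{N-1,N}(\zeta z_N)\cdots\check R_{01}(\zeta z_1)\Bigr).
\]
These operators commute with each other \cite{Sk,Vl}. By the Yang--Baxter and reflection equations, they also commute with $W$. We have $\mathsf t(1)=1$ and $\mathsf t(z_1)=S_1$, hence $\mathsf t(z_j^{\pm1})=S_j^{\pm1}$. Up to a change of basis and a scalar function, $\mathsf t(\zeta)$ is the image on $L$ of the generating function of the commuting hierarchy of $O_q$ \cite{BK05,BG}.

\begin{thm}\label{thm:xxz}
For the homogeneous XXZ chain with generic boundary parameters, the operators $\mathsf t(\zeta)$ generate $\cB(\one)$. This algebra is maximal commutative, has dimension $2^N$, and is the coordinate ring of the scheme \eqref{eq:quadrics}. Every joint eigenspace of the $\mathsf t(\zeta)$ is one-dimensional, and these eigenspaces are in bijection with the solutions of \eqref{eq:quadrics}.
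\end{thm}
\begin{proof}
The $\mathsf t(\zeta)$ lie in $\cB(\one)$ by Proposition~\ref{prop:cyc}(1). By Theorem~\ref{thm:main}, only the first assertion needs proof.

We first derive a TQ-relation over $\cB$. We have $\beta_0\det(\mathbf Q,\nabla^{-1}\mathbf Q)=C_0P(\zeta)$ for a unit $C_0\in\cB$. Applying $\hat\sigma_1$ gives $\beta_1(\sigma_1\beta_0)\det(\nabla\mathbf Q,\mathbf Q)=C_0\bar\beta_1P(t\zeta)$. The linear relation among the three vectors $\mathbf Q,\nabla^{\pm1}\mathbf Q$ thus takes the form
\begin{equation}\label{eq:TQ}
\mathsf A(\zeta)P(t\zeta)(\nabla^{-1}-1)\mathbf Q+\mathsf A\bigl(\tfrac1{t\zeta}\bigr)P(\zeta)(\nabla-1)\mathbf Q=\tau(\zeta)\,\mathbf Q ,
\end{equation}
with $\tau\in\F(\zeta)$. The left side equals $(\hat U_1-ab/t)P(t\zeta)(\hat U_0-1)\mathbf Q$, so it is polynomial and symmetric. Over $\F$ the vector $\mathbf Q$ has no zeros, by the proof of Proposition~\ref{prop:dual}. Hence $\tau$ is a $\sigma_1$-invariant Laurent polynomial.

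Let $F(\zeta)$ be the $\theta_1$-component of $\mathbf Q$. It has degree $N$, and its leading coefficient lies in $\C^*$. Dividing this component of \eqref{eq:TQ} by $F$ shows that $\tau$ has coefficients in $\cB$ and degree at most $N$. Its coefficient of $\zeta^N$ is the scalar $\chi(\xi)$, where
\[
\chi(\rho)=t^{N-1}abcd\,(\rho^{-1}-1)+\rho-1 .
\]

By \eqref{eq:univ} and \eqref{eq:TQ}, the function
\[
\tau(\zeta)-\mathsf A(\zeta)P(t\zeta)\bigl(\mathsf t(\zeta)^{-1}-1\bigr)
\]
vanishes on the $2N$ divisors $\zeta=z_j^{\pm1}$. It is regular near $(\zeta,z)=(1,\one)$, because $\mathsf t(1)=1$. So it is divisible by $P$ there, and for $z=\one$ it vanishes to order $2N$ at $\zeta=1$. Now set $z=\one$, and let $\cB'$ be the algebra generated by the $\mathsf t(\zeta)$. The $2N+1$ coefficients of $\tau$ are determined linearly by the top one and by the first $2N$ Taylor coefficients at $\zeta=1$. Hence they all lie in $\cB'$.

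Finally, \eqref{eq:TQ} determines the coefficient of $\zeta^{N-j}$ in $F$ from the higher ones and from $\tau$, upon division by $\chi(t^{-j}\xi)-\chi(\xi)$. For $j\ge1$ this number is nonzero by (G3). So $F$ has coefficients in $\cB'$. By Lemma~\ref{lem:irr}, the linear map taking an element of $E_1$ to its $\theta_1$-component is injective. Thus all the coordinates $u_{1,j}$ lie in $\cB'$. The inverse of $u_{1,0}$ is a polynomial in $u_{1,0}$, since $\cB(\one)$ is finite-dimensional. Therefore $\cB'=\cB(\one)$.
\end{proof}

\appendix

\section{The sector $L$ as an affine Hecke module}\label{app}
We recall standard facts on the Bernstein presentation \cite{Lu}. The elements
\[
Y_j=t^{j-1}\,T_j\cdots T_{N-1}T_NT_{N-1}\cdots T_1T_0\,T_1^{-1}\cdots T_{j-1}^{-1}
\]
commute, $Y_1=Y$, and $H=\C[Y_1^{\pm1},\dots,Y_N^{\pm1}]\cdot\langle T_1,\dots,T_N\rangle$. The finite Weyl group acts on weights $y=(y_1,\dots,y_N)$ by permutations and by $s_N\colon y_N\mapsto\kappa/y_N$. If $v$ is a nonzero vector of weight $y$, then $\C v+\C T_iv$ contains a nonzero vector of weight $s_iy$ in each of the following cases:
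\begin{itemize}
\item $0<i<N$ and $y_i/y_{i+1}\notin\{1,t,t^{-1}\}$;
\item $i=N$, $y_N^2\ne\kappa$ and $y_N\notin t^{N-1}\{1,ab,cd,abcd\}$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:L}]
Let $w$ be the nondecreasing word in $L$ with only negative letters. The operator $Y_j$ carries the $j$-th letter to the left end, then to the right end, and then back to its place. This gives $Y_j|w\rangle=t^{j-1}\xi_{|w_j|}|w\rangle$. The weight $y$ of $|w\rangle$ is thus a concatenation of the segments
\[
(t^N\theta_r,\ t^{N+1}\theta_r,\ \dots,\ t^{N+N_r-1}\theta_r),\qquad r=m,\dots,1.
\]
Let $W_0$ be the group of permutations inside the segments. Apply to $y$ a reduced word for a minimal representative of a coset in $W/W_0$. No step exchanges two entries of one segment unless exactly one of them has been inverted. So (G2) and (G3) allow each step, in both directions. We obtain $|W/W_0|=\dim L$ weights, which are distinct by (G3).

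Hence $L$ is the sum of these weight lines, and each line generates all the others. So $L$ is irreducible. The first entry of such a weight is either the first entry of a segment, or $\kappa$ divided by the last entry of a segment. All these cases occur, which gives the eigenvalues of $Y$.

The sum of all coordinates is a linear form on $L$ invariant under $T_1,\dots,T_N$. Therefore $\omega=e|w\rangle$ is nonzero. Finally, $L=H\omega=\C[Y_1^{\pm1},\dots,Y_N^{\pm1}]\omega$, so $\omega$ has a nonzero component in every weight line.
\end{proof}

\end{document}
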